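\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HR}{\mathrm{HR}}
\newcommand{\wHR}{\mathrm{wHR}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Weighted Hard Lefschetz Theorem for Nonrational Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge-Riemann-Minkowski relations in the intersection cohomology of
a convex polytope are statements about Lebesgue measure. We determine
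which smooth densities can take its place: the relations hold for all
polytopes, rational or not, if and only if the density satisfies them
at each point. In particular they hold for Gaussian measure and for
spherical volume, and the Hard Lefschetz theorem holds in every real
fiber of the equivariant intersection cohomology.
\end{abstract}

\maketitle

\addtocounter{section}{-1}

\section{Introduction}

Consider a simple $n$-dimensional polytope $P=\{y\mid y(v_i)\leq a_i\}$
and its volume as a function of the numbers $a_i$. McMullen's Hard
Lefschetz theorem and Hodge-Riemann-Minkowski relations \cite{M}, in
Timorin's formulation \cite{T}, give the rank and the signature of each
matrix of derivatives
\[ \bigl(\partial_a^{\alpha+\beta}\vol(P)\bigr)_{|\alpha|=|\beta|=k}. \]
For $k=1$ this is the infinitesimal Brunn-Minkowski inequality. Karu
\cite{K1} proved both statements for an arbitrary polytope, using the
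combinatorial intersection cohomology of \cite{BBFK,BL1}. His theorem
has been extended to products of different Lefschetz operators \cite{C}
and to subdivisions of fans \cite{K2}. There is now also a Hodge theory
of abstract Lefschetz modules \cite{AHL} and of combinatorial projective
bundles \cite{LP}. In all of these results the part of the volume is
played by a polynomial.

The Brunn-Minkowski inequality has an extension of another kind, due to
Pr\'ekopa \cite{P}, Borell \cite{Bo}, and Brascamp and Lieb \cite{BrL},
in which $\vol(P)$ is replaced by the integral of a density over $P$.
Borell found exactly which densities are allowed. In this paper we do
the same for Karu's theorem, in every degree and for every polytope.

Let $\Sigma$ be the normal fan in $V$ of an $n$-dimensional polytope
$P\subset V^*$, and let $l$ be the support function of $P$. The
equivariant intersection cohomology $\cL(\Sigma)$ is a free module over
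the ring $A$ of polynomial functions on $V$. We give linear functions
degree $1$. For $\xi\in V$, let $IH_\xi(\Sigma)$ be the fiber of this
module at $\xi$, and let $F_k\subset IH_\xi(\Sigma)$ be the image of the
sections of degree at most $k$. The fiber at $0$ is the usual
$IH(\Sigma)$. Every fiber has $F_k/F_{k-1}\simeq IH^k(\Sigma)$ and
carries a Poincar\'e pairing $\la\cdot,\cdot\ra_\xi$. The exponential
density $e^{y(\xi)}$ leads to the following result, in which
$\lambda_\sigma$ is the linear function agreeing with $\lambda$ on a
maximal cone $\sigma$.

\begin{theorem}[Hard Lefschetz in every fiber]\label{thm-HL}
For every $\xi\in V$ and every $k\geq0$, multiplication with $T=e^l$
induces an isomorphism
\[ T: F_k\longrightarrow IH_\xi(\Sigma)/F_{n-k-1}, \]
and $(-1)^k\la Th,h\ra_\xi>0$ for every nonzero $h\in F_k$ with
$Th\in F_{n-k}$.

The same is true if $T$ is the product of $e^l$ and finitely many
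factors $b+\lambda$ or $(b-\lambda)^{-1}$, where in each factor
$b\in\RR$, the function $\lambda$ is convex and conewise linear on
$\Sigma$, and $b+\lambda_\sigma(\xi)>0$, respectively
$b-\lambda_\sigma(\xi)>0$, for all maximal cones $\sigma$.
\end{theorem}

Karu's theorem is the case $\xi=0$, $T=e^l$, written in the language of
nilpotent orbits \cite{CKS}. Indeed, a primitive class $h\in
IH^k(\Sigma)$ has $e^lh\in F_{n-k}$ and $\la e^lh,h\ra_0=\la
l^{n-2k}h,h\ra/(n-2k)!$. For $\xi\neq0$ the operator $l$ is no longer
nilpotent.

Now let $\rho$ be any smooth function on an open set $U\subset V^*$.
Elements of $A$ act on $\rho$ as differential operators with constant
coefficients. Let $I_\rho\subset A$ be the annihilator of $\rho$. For
$P\subset U$ we define in Section~\ref{sec-weights} a symmetric form
$Q_P$ on the filtered space
\[ IH_\rho(\Sigma)=\cL(\Sigma)/I_\rho\cL(\Sigma). \]
If $P$ is simple, $Q_P$ is given by the derivatives
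$\partial_a^{\alpha+\beta}\int_P\rho$. The corresponding object for a
point $y\in U$ is the filtered space $A/I_\rho$ with the form
\[ Q_y(f,g)=(fg)(\partial)\rho\,(y). \]
We say that a form $Q$ on a filtered space satisfies $\HR_k$ if $(-1)^jQ$
is positive definite on $F_j\cap F_{j-1}^\perp$ for all $j\leq k$. It
satisfies the weak relations $\wHR_k$ if this holds with
``semidefinite'' allowed for $j=k$.

\begin{theorem}[Weighted Hodge-Riemann-Minkowski relations]\label{thm-HRM}
For each $k\geq0$ the following are equivalent:
\begin{enumerate}
\item[(a)] $Q_y$ satisfies $\wHR_k$ for every point $y\in U$;
\item[(b)] $Q_P$ satisfies $\wHR_k$ for every $n$-dimensional polytope
$P\subset U$.
\end{enumerate}
In this case the kernel of $Q_P$ on $F_k$ consists of those elements of
$F_k(A/I_\rho)$ that lie in the kernel of $Q_y$ on $F_k(A/I_\rho)$ for
all $y\in P$.
\end{theorem}

Thus the strict relations hold in all degrees for all polytopes if and
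only if they hold in all degrees at all points. The Gaussian density is
an example. For a simple polytope with Gaussian measure $\gamma(P)$ the
theorem says the following. Index the matrix
$(\partial_a^{\alpha+\beta}\gamma(P))$ by the multi-indices of size at
most $k$ supported on sets of facets with a common point. Then the
matrix is nonsingular, with one negative eigenvalue for each index of
odd size.

We prove a more general statement, Theorem~\ref{thm-main}. It allows
matrix valued densities, and it has a parameter $-1/n<\kappa\leq 0$, the
concavity exponent in Borell's theorem. Negative $\kappa$ gives the
relations for the volume of spherical polytopes. The statement fails at
$\kappa=-1/n$.

For $k=1$, condition (a) is log-concavity, and the theorem is an
infinitesimal form of the results of \cite{P,Bo,BrL}; see \cite{R} for
matrix valued densities. For $k\geq2$ log-concavity is not enough. When
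$n=1$, condition (a) is the sign condition on Hankel determinants from
the theory of P\'olya frequency functions \cite{Ka}. A connection
between total positivity and Hodge-Riemann relations appears in
\cite{MMS}. Polynomial densities describe the cohomology of toric
bundles \cite{HKM}, and for smooth toric varieties $F_k$ is the
filtration of Carrell and Lieberman \cite{CL}.

In the proof we shrink $P$ to a point. In the limit the form splits into
a product of $Q_y$ with the form on $IH(\Sigma)$, and we show that the
signature cannot go wrong as the polytope grows back. For this we write
multiplication with $l$ as a signed sum of squares of restrictions to
the faces of odd codimension. This extends McMullen's restriction to
facets \cite{M}, which is partly generalized in \cite{K1}, to all
polytopes. A factorization of the Lefschetz operator plays a similar
role in \cite{EW}.

We use Karu's theorem and do not reprove it. The results give no new
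inequalities for the $h$-vector and say nothing about nonprojective
fans.

\section{Intersection cohomology of fans}

Let $V$ be a Euclidean space of dimension $n$. Its subspaces, quotients
and their duals have the induced metrics. We write $A=\Sym V^*$, and
$A_\sigma$ for the ring of polynomial functions on the span of a cone
$\sigma$. A bar over a module denotes its quotient by the ideal
generated by linear functions. Our degrees are half of those in
\cite{K1}.

\subsection{The sheaf $\cL$ and its pairings}

The open subsets of a fan $\Sigma$ are its subfans. The equivariant
intersection cohomology sheaf $\cL$ is the graded sheaf of modules over
the conewise polynomial functions such that $\cL_0=\RR$ and, for
$\sigma\neq0$, the stalk $\cL_\sigma$ is free over $A_\sigma$ and
restriction induces
$\overline{\cL_\sigma}\simeq\overline{\cL(\partial\sigma)}$. This sheaf
is flabby. We write $\cL(\sigma,\partial\sigma)$ for the kernel of
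$\cL_\sigma\to\cL(\partial\sigma)$, and
$IH(\Sigma)=\overline{\cL(\Sigma)}$.

The sheaf $\cL$ embeds as a direct summand in the sheaf of conewise
polynomial functions on any simplicial subdivision, with $1\mapsto1$.
For a simplicial cone $\delta$, let $\Phi_\delta$ be the product of
equations of its facets, chosen nonnegative on $\delta$ and with wedge
product of length $1$. Following Brion \cite{B}, put
\[ \la f,g\ra_\sigma=\sum_\delta\frac{f_\delta\, g_\delta}{\Phi_\delta},
\qquad f,g\in\cL_\sigma, \]
where $\delta$ runs over the cones of the subdivision that lie in
$\sigma$ and have dimension $\dim\sigma$. This is a rational function on
$\Span\sigma$. For a complete fan let
$\la f,g\ra=\sum_{\dim\sigma=n}\la f,g\ra_\sigma$. We need the following
known results.

\begin{theorem}\label{thm-known}
Let $\Sigma$ be a complete fan and $\sigma$ a cone.
\begin{enumerate}
\item[(a)] {\rm(\cite{BBFK,BL2}; see also \cite[\S3.1]{K2})} The pairings
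do not depend on the subdivision or the embedding. The modules
$\cL(\Sigma)$ and $\cL(\sigma,\partial\sigma)$ are free of finite rank
over $A$ and $A_\sigma$, and the pairings
\[ \cL(\Sigma)\times\cL(\Sigma)\longrightarrow A,\qquad
\cL(\sigma,\partial\sigma)\times\cL_\sigma\longrightarrow A_\sigma \]
are perfect.
\item[(b)] {\rm(\cite{K1})} Let $l$ be strictly convex and conewise linear
on $\Sigma$, and let $2i\leq n$. Then $l^{n-2i}:IH^i(\Sigma)\to
IH^{n-i}(\Sigma)$ is an isomorphism, and $(-1)^i\la l^{n-2i}e,e\ra>0$ for
every nonzero $e\in IH^i(\Sigma)$ that is primitive, meaning
$l^{n-2i+1}e=0$.
\end{enumerate}
\end{theorem}

\subsection{The local pairing}

\begin{lemma}\label{lem-res}
The function $\la f,g\ra_\sigma$ has at most simple poles, and they lie
along the spans of the facets of $\sigma$. If $\sigma'$ is a facet with
unit inner normal $\nu\in A_\sigma^1$, then $\nu\la f,g\ra_\sigma$
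restricts to $\la f,g\ra_{\sigma'}$ on $\Span\sigma'$.
\end{lemma}

{\bf Proof.} If $\delta'$ is a facet of a simplicial cone $\delta$, with
unit inner normal $\nu$, then $\Phi_\delta/\nu$ restricts to
$\Phi_{\delta'}$. A wall of the subdivision that is interior to $\sigma$
lies in two cones with opposite normals, so its two residues cancel. The
other walls subdivide the facets of $\sigma$. \qed

\begin{lemma}\label{lem-local}
Let $v$ lie in the relative interior of a cone $\sigma\neq0$. Then
$\cL_\sigma$ has a homogeneous basis $\{e_i\}$ with
\[ 2\deg e_i<\dim\sigma,\qquad
\la e_i,e_j\ra_\sigma(v)=(-1)^{\deg e_i}\delta_{ij}. \]
\end{lemma}

{\bf Proof.} We use the primitive embedding of \cite{K1}. The projection
$\pi$ along $v$ maps $\partial\sigma$ isomorphically to a complete fan
$\Lambda$ of dimension $d=\dim\sigma-1$. Let $x$ be a linear function
with $x(v)=1$. Its restriction to $\partial\sigma$ defines a strictly
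convex function $\psi$ on $\Lambda$, and
$\overline{\cL(\partial\sigma)}=IH(\Lambda)/\psi IH(\Lambda)$. Choose
homogeneous $p_i\in\cL(\Lambda)$ representing a basis of the primitive
classes. By Theorem~\ref{thm-known}(b) we may take the functions
$e_i=\pi^*p_i$ as a basis of $\cL_\sigma$. Here $\sigma$ is subdivided by
joining $v$ with a simplicial subdivision of $\partial\sigma$.

For a maximal cone $\delta$ of this subdivision,
$\Phi_\delta=|v|\,(x-\pi^*\psi)\,\pi^*\Phi_{\pi(\delta)}$. Hence, at
general points near $v$,
\[ \la e_i,e_j\ra_\sigma=|v|^{-1}\sum_{s\geq0}x^{-s-1}\,
\pi^*\la\psi^sp_i,p_j\ra. \]
As the point tends to $v$ along a general line, only the term with
$s=d-\deg p_i-\deg p_j$ survives. If $\deg p_i\neq\deg p_j$, it is zero
by primitivity. On the $p_i$ of a given degree $a$ it is a definite form
of sign $(-1)^a$, and we choose the basis to be orthonormal up to this
sign. \qed

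\subsection{Faces}\label{sec-faces}

From now on $P\subset V^*$ is an $n$-dimensional polytope,
$l(v)=\max_{y\in P}y(v)$, and $\Sigma$ is the outer normal fan of $P$. A
cone $\tau\in\Sigma$ corresponds to a face $P_\tau$ of dimension
$n_\tau=n-\dim\tau$. If $y_\tau\in P_\tau$, then the polytope
$P_\tau-y_\tau\subset\tau^\perp$ has normal fan $\Sigma/\tau$. The cones
of this fan are the images $\sigma/\tau$ in $V/\Span\tau$ of the cones
$\sigma\supset\tau$.

Define a sheaf $\cL^\tau$ on $\Sigma$ by
\[ \cL^\tau_\sigma=A_\sigma\otimes_{A_{\sigma/\tau}}\cL_{\sigma/\tau}
\quad\text{if }\sigma\supset\tau,\qquad
\cL^\tau_\sigma=0\quad\text{otherwise.} \]
The orthogonal splitting of $\Span\tau$ identifies it with the tensor
product over $\RR$ of $A_\tau$ and the sheaf $\cL$ of $\Sigma/\tau$. So
$\cL^\tau$ is flabby, and
$\cL^\tau(\Sigma)=A\otimes_{\Sym\tau^\perp}\cL(\Sigma/\tau)$. The
function $l$ acts on it as the sum of $y_\tau$ and the support function
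of $P_\tau-y_\tau$. Extending scalars in the pairings of $\Sigma/\tau$
gives pairings $\la\cdot,\cdot\ra^\tau_\sigma$ and
$\la\cdot,\cdot\ra^\tau$.

\section{Lefschetz triples}

\subsection{The bilinear relations}

\begin{definition}
A {\em Lefschetz triple} $(H,L,Q)$ consists of a graded vector space
$H=\bigoplus_{j\geq0}H^j$ with finite dimensional pieces, a linear map
$L$ of degree $1$, and a symmetric bilinear form $Q$ on $H$, such that
\[ Q(Lf,g)=c_{i+j}\,Q(f,g),\qquad f\in H^i,\ g\in H^j, \]
for some positive constants $c_0,c_1,\ldots$. Its {\em primitive spaces}
and {\em null spaces} are
\[ \Pi^j=\{h\in H^j\mid Q(h,H^{j-1})=0\},\qquad
R^j=\{h\in H^j\mid Q(h,H^j)=0\}. \]
The triple satisfies $\HR_k$ if $(-1)^jQ$ is positive definite on $\Pi^j$
for $j\leq k$. It satisfies $\wHR_k$ if it satisfies $\HR_{k-1}$ and
$(-1)^kQ\geq0$ on $\Pi^k$.
\end{definition}

A filtered space with a form gives a triple with $H^j=F_j$, with $L$ the
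inclusion, and with $c_d=1$. The definition then agrees with the one in
the introduction.

A homogeneous vector orthogonal to $H^j$ is orthogonal to $H^i$ for
$i\leq j$. The map $L:H^{j-1}\to H^j$ multiplies $Q$ by a positive
constant. If $Q$ is nondegenerate on $H^{j-1}$, this map is therefore
injective and we have an orthogonal decomposition
\begin{equation}\label{eq-dec}
H^j=LH^{j-1}\oplus\Pi^j.
\end{equation}
Call the number of negative squares of a form its {\em index}, and put
$g_i=\dim H^i-\dim H^{i-1}$. By induction, \eqref{eq-dec} gives two
criteria.
\begin{enumerate}
\item[(S1)] $\HR_k$ holds if and only if, for each $j\leq k$, the form $Q$
is nondegenerate on $H^j$ with index $\sum_{i\leq j,\ i\text{ odd}}g_i$.
\item[(S2)] Assume $\HR_{k-1}$. Then the index of $(-1)^kQ$ on $H^k$ is at
least $q_k=g_{k-1}+g_{k-3}+\cdots$, with equality if and only if
$\wHR_k$ holds. In that case $R^k=\{h\in\Pi^k\mid Q(h,h)=0\}$.
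\end{enumerate}

\subsection{Families of triples}

In a family of triples, the space $H$ and the constants $c_d$ are fixed.
We choose norms on the spaces $H^j$ and write $\|Q(h,\cdot)\|_j$ for the
norm of the functional $Q(h,\cdot)$ on $H^j$. The letter $C$ denotes
positive constants that may change from line to line.

\begin{lemma}\label{lem-est}
If a triple satisfies $\wHR_k$, then
\begin{enumerate}
\item[(a)] $(-1)^kQ(h,h)\geq-C\,\|Q(h,\cdot)\|_{k-1}^2$ for $h\in H^k$;
\item[(b)] $\|Q(h,\cdot)\|_k^2\leq C\,(-1)^kQ(h,h)$ for $h\in\Pi^k$.
\end{enumerate}
One constant $C$ works for a compact continuous family of such triples.
\end{lemma}

{\bf Proof.} For (a), write $h=Lg+p$ as in \eqref{eq-dec}. On $H^{k-1}$
we have $Q(h,\cdot)=c_{2k-2}Q(g,\cdot)$, so
$|g|\leq C\|Q(h,\cdot)\|_{k-1}$. Also
$(-1)^kQ(h,h)\geq(-1)^kQ(Lg,Lg)\geq-C|g|^2$. For (b), note that $Q(h,g)$
depends only on the primitive component of $g\in H^k$, and apply the
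Cauchy-Schwarz inequality on $\Pi^k$. The constants are controlled by
$L$, by $Q$, and by the inverse of $Q$ on $H^{k-1}$, all of which vary
continuously. \qed

\begin{lemma}\label{lem-persist}
Let $(H,L_t,Q_t)$ be a smooth family of triples satisfying $\wHR_k$, with
$t$ in an interval. Suppose that $\dot Q_t(f,g)=Q_t(\lambda f,g)$ for a
linear map $\lambda$ of degree $1$, and that, locally uniformly in $t$,
\[ (-1)^kQ_t(\lambda h,h)\geq-C\,(-1)^kQ_t(h,h),\qquad h\in\Pi^k_t. \]
Then $R^k_{t_0}\subset R^k_t$ whenever $t\leq t_0$.
\end{lemma}

{\bf Proof.} Let $\pi_t$ be the projection onto $\Pi^k_t$ in
\eqref{eq-dec}. Solve $\dot h_t=\dot\pi_th_t$ with
$h_{t_0}\in R^k_{t_0}$. Since $\pi\dot\pi\pi=0$, the vector $e=(1-\pi)h$
satisfies $\dot e=-\pi\dot\pi e$, so it is zero. Hence $h_t\in\Pi_t^k$
and $\pi_t\dot h_t=0$. The function $\phi(t)=(-1)^kQ_t(h_t,h_t)\geq0$ now
satisfies
\[ \dot\phi=(-1)^kQ_t(\lambda h_t,h_t)\geq-C\phi,\qquad \phi(t_0)=0. \]
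Thus $\phi(t)=0$ and $h_t\in R_t^k$ for $t\leq t_0$. For $g\in H^{k-1}$,
differentiating $Q_t(h_t,g)=0$ gives
$Q_t(\dot h_t,g)=-Q_t(h_t,\lambda g)=0$. So $\dot h_t$ is primitive and
is killed by $\pi_t$. Therefore $h_t$ is constant for $t\leq t_0$. \qed

\subsection{Products}

Fix a real number $\kappa$ with
\[ \kappa\leq0,\qquad 1+\kappa n>0. \]
The pairing on $IH(\Sigma)$ is extended by zero to classes whose degrees
do not add up to $n$.

\begin{lemma}\label{lem-prod}
Let $(M,z,w)$ be a triple with $c_d=1-\kappa d$ that satisfies $\wHR_k$.
Then $IH(\Sigma)\otimes M$, with
\[ L=z+\kappa l,\qquad Q(f\otimes m,g\otimes m')=\la e^lf,g\ra\, w(m,m'), \]
is a triple satisfying $\wHR_k$. Its null space in degree $k$ is
$1\otimes R^k(M)$.
\end{lemma}

{\bf Proof.} Since $\la e^l\,lf,g\ra=(n-\deg f-\deg g)\la e^lf,g\ra$, this
is a triple with constants $1+\kappa n-\kappa d$.

Choose orthogonal bases of the primitive spaces of $IH(\Sigma)$ and of
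$M$. In degrees up to $k$ the product is an orthogonal sum of $L$-stable
blocks, one for each pair of basis vectors $e\in IH^i(\Sigma)$ and
$p\in\Pi^j(M)$. The block is spanned by the vectors $l^ae\otimes z^bp$
with $0\leq a\leq d$, where $d=n-2i$. If $w(p,p)=0$, then $j=k$ and the
only such vector of degree at most $k$ is $1\otimes p$. It remains to
show that the blocks with $w(p,p)\neq0$ satisfy $\HR_k$.

Put $m=\min(r,d)$ and $\gamma_s=c_{2j}c_{2j+1}\cdots c_{2j+s-1}$, with
$\gamma_0=1$. The Gram matrix of the block in degree $i+j+r$ is
$\la l^de,e\ra\,w(p,p)\,G_r$, where
\[ G_r=\Bigl(\frac{\gamma_{2r-a-b}}{(d-a-b)!}\Bigr)_{0\leq a,b\leq m} \]
and $1/s!=0$ for $s<0$. Write $(x)_s=x(x+1)\cdots(x+s-1)$. We use the
classical formula
\begin{equation}\label{eq-hankel}
\det\Bigl(\frac{(\alpha)_{a+b}}{\Gamma(\beta+a+b)}\Bigr)_{0\leq a,b\leq m}
=\prod_{s=0}^m\frac{s!\,(\alpha)_s\,(\beta-\alpha)_s}{\Gamma(\beta+m+s)}.
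\end{equation}
For $\beta>\alpha>0$ it is the determinant of moments of the beta
distribution, a case of Selberg's integral \cite[Ch.~8]{AAR}, and both
sides are entire functions. Suppose $\kappa<0$. Reverse the order of the
rows and columns of $G_r$, and take $\alpha=2j+2r-2m-1/\kappa$ and
$\beta=d+1-2m$. This gives
\[ \det G_r=\prod_{s=0}^m\Bigl[(-1)^s\,
\frac{s!\,\gamma_{2r-2m+s}}{(d-m+s)!}
\prod_{t=1}^{s}\bigl(1+\kappa(d+t-2j-2r)\bigr)\Bigr], \]
which holds for $\kappa=0$ by continuity. Since $d+t-2j-2r\leq n$, the
factors of the inner product are positive. So $G_r$ is nonsingular, and
its determinant has sign $(-1)^{m(m+1)/2}$. By \eqref{eq-dec}, the
primitive part of the block in degree $i+j+r$ is zero for $r>d$. For
$r\leq d$ it is a line on which $Q$ has sign $(-1)^{i+j+r}$. \qed

\section{Weights}\label{sec-weights}

\subsection{Distributions on the polytope}

For $f,g\in\cL(\Sigma)$ consider the function on $V$
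\[ \la e^lf,g\ra=\sum_\delta\frac{e^{l_\delta}f_\delta\, g_\delta}{\Phi_\delta}, \]
where $\delta$ runs over the maximal cones of a simplicial subdivision.
The residues cancel as in Lemma~\ref{lem-res}, so this function is
entire. Let $\Phi=\prod_\delta\Phi_\delta$. The points $l_\delta\in V^*$
are vertices of $P$, hence $\Phi\la e^lf,g\ra$ is the Laplace transform of
a distribution supported on the vertices. If the transform of a
compactly supported distribution stays entire after division by a
polynomial, then the quotient is the transform of a distribution whose
support has the same convex hull \cite[Theorem~7.3.2]{H}. Thus there is a
unique distribution $\mu_{f,g}=\mu^l_{f,g}$ with support in $P$ such that
\[ \mu_{f,g}\bigl(y\mapsto e^{y(\xi)}\bigr)=\la e^lf,g\ra(\xi). \]
By Brion's formula, $\mu_{1,1}$ is Lebesgue measure on $P$.

Every smooth function on $V^*$ has the form $\Phi(\partial)\psi$, because
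$\Phi$ is a product of linear factors, and
\[ \mu_{f,g}\bigl(\Phi(\partial)\psi\bigr)=\sum_\delta
\bigl((f_\delta\,g_\delta\,\Phi/\Phi_\delta)(\partial)\psi\bigr)(l_\delta). \]
So $\mu^l_{f,g}$ depends smoothly on $l$, and for $\lambda$ conewise
linear on $\Sigma$,
\begin{equation}\label{eq-der}
\frac{d}{dt}\,\mu^{l+t\lambda}_{f,g}=\mu^{l+t\lambda}_{\lambda f,g}.
\end{equation}
Let $u\in V^*$, $t>0$, $d=\deg f+\deg g$, and let $E$ be the Euler vector
field on $V^*$. Testing on exponentials gives
\begin{align}
\mu_{uf,g}(\phi)&=\mu_{f,g}(\partial_u\phi), \label{eq-u}\\
\mu^{tl}_{f,g}(\phi)&=t^{n-d}\,\mu_{f,g}\bigl(y\mapsto\phi(ty)\bigr),
\label{eq-scale}\\
\mu_{lf,g}(\phi)&=\mu_{f,g}\bigl((n-d+E)\phi\bigr). \label{eq-euler}
\end{align}

\subsection{The weighted form}\label{sec-form}

Let $z$ be a variable of degree $1$.

\begin{definition}
A {\em weight} on an open set $U\subset V^*$ is a graded $A[z]$-module $M$
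with a smooth family of symmetric bilinear forms $w_y$, $y\in U$, such
that
\begin{enumerate}
\item $w_y(um,m')=\partial_uw_y(m,m')$ for all $u\in V^*$;
\item $M_y=(M,z+\kappa y,w_y)$ is a Lefschetz triple with
$c_d=1-\kappa d$.
\end{enumerate}
\end{definition}

A smooth function $\rho$ on $U$ defines a weight $M_\rho$ as follows. Put
\[ W(y,s)=(1+\kappa s)^{1/\kappa}\rho\Bigl(\frac{y}{1+\kappa s}\Bigr), \]
which means $e^s\rho(y)$ if $\kappa=0$. Let $z$ act as $\partial_s$, and
set $w_y(f,g)=(fg)(\partial)W(y,0)$. Condition (2) is Euler's identity
for the derivatives of $W$. We let $M_\rho$ be the quotient of $A[z]$ by
the ideal generated by the homogeneous elements that annihilate $W$.

Given a weight and a polytope $P\subset U$, define
\[ H_P=\cL(\Sigma)\otimes_AM,\qquad L=z+\kappa l, \]
\[ Q(f\otimes m,g\otimes m')=\mu_{f,g}\bigl(y\mapsto w_y(m,m')\bigr). \]
The form is well defined by \eqref{eq-u}. The two conditions on a weight
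give
\[ w(zm,m')=\bigl(1-\kappa(\deg m+\deg m')-\kappa E\bigr)w(m,m'). \]
Together with \eqref{eq-euler}, this shows that $H_P$ is a Lefschetz
triple with $c_d=1+\kappa n-\kappa d$.

\begin{theorem}\label{thm-main}
Let $\kappa\leq0$ and $1+\kappa n>0$. For a weight $M$ on $U$ and
$k\geq0$, the following are equivalent:
\begin{enumerate}
\item[(a)] $M_y$ satisfies $\wHR_k$ for all $y\in U$;
\item[(b)] $H_P$ satisfies $\wHR_k$ for all $n$-dimensional polytopes
$P\subset U$;
\item[(c)] $H_P$ satisfies $\wHR_k$ for all $n$-dimensional boxes
$P\subset U$ with edges parallel to a fixed orthonormal basis.
\end{enumerate}
If they hold, then
\begin{equation}\label{eq-null}
R^k(H_P)=1\otimes\bigcap_{y\in P}R^k(M_y).
\end{equation}
\end{theorem}

For $\kappa=0$ and $M=M_\rho$ we have $M^k=F_k(A/I_\rho)$. Since
$\cL(\Sigma)$ is free, also $H_P^k=F_kIH_\rho(\Sigma)$, and $Q$ is the
form $Q_P(f,g)=\mu_{f,g}(\rho)$ of the introduction. So
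Theorem~\ref{thm-HRM} is a special case.

The triple $H_P$ does not depend on the choice of origin in $V^*$. Moving
the origin to $y_0$ replaces $l$ by $l-y_0$ and $z$ by $z+\kappa y_0$. The
construction also applies to the sheaves $\cL^\tau$. It gives
distributions $\mu^\tau_{f,g}$ supported in $P_\tau$, which satisfy the
same identities with $n_\tau$ in place of $n$, and triples
$H_\tau=\cL^\tau(\Sigma)\otimes_AM$ with forms $Q^\tau$. By
Section~\ref{sec-faces}, $H_\tau$ is the triple of the polytope $P_\tau$
for the restriction of the weight to the affine span of $P_\tau$.

\subsection{Examples}\label{sec-ex}

For a nonzero function $\rho$, the condition $\wHR_1$ on $M_\rho$ says that
$\rho>0$ and $\rho\,\partial_u^2\rho\leq(1-\kappa)(\partial_u\rho)^2$ for
all $u$. This is Borell's condition that $\rho^\kappa/\kappa$, or
$\log\rho$ if $\kappa=0$, be locally concave. We now look at higher
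degrees.

\smallskip\noindent{\em Exponential densities.} Let $\kappa=0$ and
$\rho=e^{y(\xi)}$. Then $M_\rho=\RR[z]$ has no primitive elements of
positive degree, so it satisfies $\HR_k$ for all $k$. Here
$IH_\rho(\Sigma)=IH_\xi(\Sigma)$ and $Q(f,g)=\la e^lf,g\ra_\xi$.

\smallskip\noindent{\em Gaussian measure.} Let $\kappa=0$ and
$\rho=e^{-|y|^2/2}$. Identifying $V$ with $V^*$, we have
\[ (fg)(\partial)\rho\,(y)=\rho(y)\int(fg)(\sqrt{-1}\,p-y)\,d\gamma(p). \]
This form is positive definite on the polynomials that are even about
the point $-y$, and negative definite on those that are odd. By (S1),
$\HR_k$ holds for all $k$. Here $IH_\rho(\Sigma)$ is all of $\cL(\Sigma)$.
For a simple polytope this is the face ring, and \eqref{eq-der} gives the
statement in the introduction.

\smallskip\noindent{\em Spherical volume.} Let $N>n-1$, $\kappa=-1/N$ and
$\rho=(1+|y|^2)^{-N/2}$. With $x=1+\kappa s$, the Riesz formula for the
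light cone \cite[Ch.~VII]{FK} gives, for a constant $c>0$,
\[ W=(x^2+|y|^2)^{-N/2}=c\int_{p_0>|p|}e^{-xp_0+\sqrt{-1}\,y(p)}
(p_0^2-|p|^2)^{\frac{N-n-1}{2}}\,dp_0\,dp. \]
At $y=0$, the form $(fg)(\partial)W$ on $A[z]^j$ is therefore positive
definite on the polynomials that are even in the variables of $A$, and
negative definite on those that are odd. Since $W$ is invariant under
rotations of $(x,y)$, the signature is the same at every point. By (S1),
$\HR_k$ holds for all $k$. Theorem~\ref{thm-main} applies when $N>n$. For
$N=n+1$, the integral $\int_P\rho$ is the volume of the spherical polytope
obtained from $P$ by central projection.

For $N=n$, that is $\kappa=-1/n$, the constant $c_0$ of $H_P$ is zero.
Then $L(1\otimes1)$ is a nonzero primitive vector of square zero,
although all $M_y$ satisfy the strict relations. So the theorem does not
extend to $\kappa=-1/n$.

\smallskip\noindent{\em Powers of a linear function.} Let $\kappa=0$,
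$k-1<\theta<k$, and $\rho=y_1^\theta$ on $\{y_1>0\}$. Letting
$\beta\to\infty$ in \eqref{eq-hankel}, after rescaling, gives
$\det((\alpha)_{a+b})=\prod_ss!\,(\alpha)_s$. Hence
\[ \det(\partial_1^{a+b}\rho)_{0\leq a,b\leq j}
=\prod_{s=0}^js!\,(-\theta)_s\,y_1^{\theta-2s}. \]
So $\HR_k$ holds and $\wHR_{k+1}$ fails. Each degree therefore imposes a
new condition. In particular, for the log-concave density $\sqrt{y_1}$ the
relations in degree $2$ fail on some box.

\smallskip

The theorem also gives an inequality of Brunn-Minkowski type in each
degree. For $k=0$ it is Pr\'ekopa's inequality for polytopes with a
common normal fan. The computation is the usual one for the curvature of
a Hodge bundle.

\begin{corollary}
Let $\kappa=0$, let $U$ be convex, and suppose all $M_y$ satisfy
$\wHR_{k+1}$. Then $\log|\det Q|_{H_P^k}|$ is a concave function of the
polytope $P\subset U$ with normal fan $\Sigma$, with respect to Minkowski
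combinations.
\end{corollary}

{\bf Proof.} Let $G$ be the Gram matrix of $Q$ on $H_P^k$ along a line
$l+t\lambda$. For $h\in H_P^k$ write $\lambda h=zDh+\vartheta h$ with
$\vartheta h\in\Pi^{k+1}$. By \eqref{eq-der}, $G^{-1}\dot G=D$ and
$\ddot G(h,h)=Q(Dh,Dh)+Q(\vartheta h,\vartheta h)$. Since $\vartheta$
vanishes on $zH_P^{k-1}$,
\[ \frac{d^2}{dt^2}\log|\det G|=\tr(G^{-1}\ddot G)-\tr D^2
=\sum_i\frac{Q(\vartheta p_i,\vartheta p_i)}{Q(p_i,p_i)}\leq0, \]
where $\{p_i\}$ is an orthogonal basis of $\Pi^k$. \qed

\section{Restriction to faces}

On a simplicial fan, a nonnegative conewise linear function is a
nonnegative combination of functions supported on the stars of rays.
McMullen's argument starts from this fact. On a general fan such
functions need not exist. The following theorem replaces them, with
contributions from all cones of odd dimension.

\begin{theorem}\label{thm-sos}
Let $\lambda\geq0$ be a conewise linear function on $\Sigma$. There are
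finitely many cones $\tau_i\in\Sigma$, possibly repeated, of dimensions
$2a_i+1$, and morphisms of sheaves of modules
$r_i:\cL\to\cL^{\tau_i}$ of degrees $-a_i$, such that
\begin{equation}\label{eq-sos}
\lambda\,\la f,g\ra_\sigma=\sum_{\tau_i\subset\sigma}(-1)^{a_i}
\la r_if,r_ig\ra^{\tau_i}_\sigma
\end{equation}
for all $\sigma\in\Sigma$ and $f,g\in\cL_\sigma$.
\end{theorem}

{\bf Proof.} For $\sigma=0$ both sides vanish. Suppose that we have
constructed the $r_i$ with $\dim\tau_i<d$, so that \eqref{eq-sos} holds
for cones of dimension less than $d$. Let $\dim\sigma=d$, and let
$\beta(f,g)$ be the left side of \eqref{eq-sos} minus the terms on the
right with $\tau_i\neq\sigma$. We apply Lemma~\ref{lem-res} to $\sigma$
and to the cones $\sigma/\tau_i$. It shows that $\beta(f,g)$ has at most
simple poles along the facets of $\sigma$, and that the residue along a
facet $\sigma'$ is the difference of the two sides of \eqref{eq-sos} for
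$\sigma'$. This difference is zero. So $\beta$ is a symmetric
$A_\sigma$-bilinear form of degree $1-d$ with values in $A_\sigma$.

Choose $v$ and $\{e_j\}$ as in Lemma~\ref{lem-local}. Since
$2\deg e_j\leq d-1$, the form $\beta$ is zero if $d$ is even. Let
$d=2a+1$. Then $\beta(e_i,e_j)=0$ unless both $e_i$ and $e_j$ have degree
$a$. On the real span $G$ of the basis vectors of degree $a$, the form
$\beta$ takes real values. We claim that
\begin{equation}\label{eq-claim}
(-1)^a\beta(f,f)\geq0,\qquad f\in G.
\end{equation}

Consider one of the maps $r=r_i$, with $\tau=\tau_i$ a proper face of
$\sigma$, and put $b=a_i$. The map $r$ preserves vanishing on
$\partial\sigma$. So for $g\in\cL^\tau_\sigma$ the functional
$\la r(\cdot),g\ra^\tau_\sigma$ takes polynomial values on
$\cL(\sigma,\partial\sigma)$. By Theorem~\ref{thm-known}(a) it equals
$\la\cdot,r^*g\ra_\sigma$ for some $r^*g\in\cL_\sigma$, and $r^*$ has
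degree $b+1$. The two functionals agree on all of $\cL_\sigma$, because
the product of the equations of the facets multiplies $\cL_\sigma$ into
$\cL(\sigma,\partial\sigma)$.

Let $\{e'_j\}$ be the basis given by Lemma~\ref{lem-local} for the cone
$\sigma/\tau$ and the image of $v$. This cone has dimension $2(a-b)$, so
$\deg e'_j\leq a-b-1$. For $f\in G$ write $rf=\sum\phi_je'_j$ with
$\phi_j\in A_\sigma$. If $\deg e_j'<a-b-1$, then $r^*e_j'$ has degree less
than $a$ and involves no basis vector of $G$. Hence
\[ \pm\phi_j(v)=\la rf,e'_j\ra^\tau_\sigma(v)=\la f,r^*e_j'\ra_\sigma(v)=0. \]
Only the $e'_j$ of degree $a-b-1$ contribute at $v$, and therefore
$(-1)^{a-b-1}\la rf,rf\ra^\tau_\sigma(v)\geq0$. Evaluating the constant
$\beta(f,f)$ at $v$, we get
\[ (-1)^a\beta(f,f)=\lambda(v)\,(-1)^a\la f,f\ra_\sigma(v)
+\sum_{\tau_i\subsetneq\sigma}(-1)^{a-a_i-1}
\la r_if,r_if\ra^{\tau_i}_\sigma(v). \]
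All terms are nonnegative, which proves \eqref{eq-claim}.

Now write $(-1)^a\beta|_G$ as a sum of squares of linear functionals on
$G$. Extend each of them by zero on the other basis vectors to an
$A_\sigma$-linear map $r:\cL_\sigma\to A_\sigma=\cL^\sigma_\sigma$ of degree
$-a$. With these new maps, \eqref{eq-sos} holds for $\sigma$. Each of them
extends to a morphism $\cL\to\cL^\sigma$. Indeed, it is zero on the cones
that do not contain $\sigma$. Once it is defined on the boundary of a
cone $\sigma''\supsetneq\sigma$, it lifts to the stalk at $\sigma''$,
because $\cL_{\sigma''}$ is free and $\cL^\sigma$ is flabby. \qed

\medskip

Sum \eqref{eq-sos} over the maximal cones. By
Theorem~\ref{thm-known}(a), the map $r_i$ on global sections has an
$A$-linear adjoint $r_i^*:\cL^{\tau_i}(\Sigma)\to\cL(\Sigma)$ of degree
$a_i+1$. Thus
\begin{equation}\label{eq-global}
\la\lambda f,g\ra=\sum_i(-1)^{a_i}\la r_if,r_ig\ra^{\tau_i},\qquad
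\la r_if,g'\ra^{\tau_i}=\la f,r_i^*g'\ra.
\end{equation}
The maps $r_i$ commute with conewise polynomial functions, so we may
replace $f$ by $e^{tl}f$. It follows that the same two identities hold
for the distributions $\mu$, and hence for the weighted forms, of every
polytope $tP$.

\section{Proof of the main theorem}

We prove Theorem~\ref{thm-main}, and then deduce Theorem~\ref{thm-HL}.
The implication from (b) to (c) is trivial.

One inclusion in \eqref{eq-null} holds for every weight. Let
$m\in R^k(M_y)$ for all $y\in P$, and let $\deg m'\leq k$. The function
$w_y(m,m')$ vanishes on $P$ together with all its derivatives, so it is
killed by every distribution supported in $P$ \cite[Theorem~2.3.3]{H}.
Hence $1\otimes m\in R^k(H_P)$.

\subsection{Shrinking the polytope}\label{sec-shrink}

Put the origin in the interior of $P$, so that $l\geq0$. For $0<t\leq1$,
the polytope $tP$ and its faces give forms $Q_t$ and $Q_t^\tau$ on the
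fixed spaces $H=H_P$ and $H_\tau$, with operators $L_t=z+\kappa tl$. By
\eqref{eq-der}, $\dot Q_t(f,g)=Q_t(lf,g)$.

For each $\tau$, including $\tau=0$, choose a homogeneous basis $\{e_i\}$
of $\cL^\tau(\Sigma)$ that contains $1$. Fix inner products on the spaces
$M^j$, and define on $H_\tau$
\[ \Bigl|\sum e_i\otimes m_i\Bigr|^2=\sum|m_i|^2,\qquad
S_t(e_i\otimes m)=t^{\deg e_i-n_\tau/2}\,e_i\otimes m. \]
Let $\tilde Q^\tau_t=Q^\tau_t(S_t\,\cdot,S_t\,\cdot)$ and
$\tilde L_t=S_t^{-1}L_tS_t$. By \eqref{eq-scale},
\[ \tilde Q_t^\tau(e_i\otimes m,e_j\otimes m')
=\mu^\tau_{e_i,e_j}\bigl(y\mapsto w_{ty}(m,m')\bigr). \]
If $le_i=\sum\phi_{ij}e_j$ with $\phi_{ij}\in A$, then
\[ \tilde L_t(e_i\otimes m)=e_i\otimes zm
+\kappa\sum_j t^{\deg\phi_{ij}}\,e_j\otimes\phi_{ij}m. \]
So the rescaled triples form a continuous family over $0\leq t\leq1$. Its
member at $t=0$ is the product of $IH(\Sigma/\tau)$ and $M_0$ from
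Lemma~\ref{lem-prod}.

\subsection{From points to polytopes}

Assume (a). We prove (b) and \eqref{eq-null} by induction on $n$ and, for
fixed $n$, on $k$. For $n=0$ there is nothing to prove. Let $n>0$. The
induction assumptions and Lemma~\ref{lem-prod} show that, for all
$0\leq t\leq1$, the form $\tilde Q_t$ satisfies $\HR_{k-1}$ and the forms
$\tilde Q^\tau_t$ with $\tau\neq0$ satisfy $\wHR_k$. For $h\in H^k$ put
\[ N_t(h)=\max\{Q_t(h,S_tg)\mid g\in H^k,\ |g|\leq1\}. \]

\begin{lemma}\label{lem-key}
There is a constant $C$ such that, for all $0<t\leq1$ and $h\in H^k$,
\[ (-1)^kQ_t(lh,h)\geq-\frac{C}{t}\,N_t(h)^2. \]
\end{lemma}

{\bf Proof.} By \eqref{eq-global} with $\lambda=l$, the left side is a sum
of terms $(-1)^{k-a}Q^\tau_t(rh,rh)$. Here $\dim\tau=2a+1$ and
$rh\in H_\tau^{k-a}$, so we may assume $a\leq k$. Apply
Lemma~\ref{lem-est}(a) in degree $k-a$ to the compact family
$\tilde Q^\tau_t$ and the vector $S_t^{-1}rh$. Since
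$Q^\tau_t(rh,S_tg)=Q_t(h,r^*S_tg)$, we get
\[ (-1)^{k-a}Q^\tau_t(rh,rh)\geq
-C\max\{Q_t(h,r^*S_tg)^2\mid g\in H_\tau^{k-a-1},\ |g|\leq1\}. \]
Let $e'$ be one of the basis vectors of $\cL^\tau(\Sigma)$, and write
$r^*e'=\sum\phi_je_j$. Since $r^*$ has degree $a+1$ and $n-n_\tau=2a+1$,
\[ S_t^{-1}r^*S_t(e'\otimes m)=\sum_jt^{\deg\phi_j-1/2}\,e_j\otimes\phi_jm. \]
Hence $|S_t^{-1}r^*S_tg|\leq Ct^{-1/2}|g|$, and the lemma follows. \qed

\begin{lemma}\label{lem-weak}
The form $Q_t$ satisfies $\wHR_k$ for $0<t\leq1$.
\end{lemma}

{\bf Proof.} For $\epsilon>0$ consider the quadratic forms on $H^k$
\[ B_t(h)=(-1)^kQ_t(h,h)+\epsilon t^n|h|^2. \]
The rescaled forms $\tilde B_t=B_t\circ S_t$ extend continuously to $t=0$,
because for $h=\sum e_i\otimes m_i$,
\[ \tilde B_t(h)=(-1)^k\tilde Q_t(h,h)+\epsilon\sum_it^{2\deg e_i}|m_i|^2. \]
By (S2) and compactness, if $\epsilon$ is small then $\tilde B_t$ has index
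at least $q_k$ for all $0\leq t\leq1$. By Lemma~\ref{lem-prod}, the form
$(-1)^k\tilde Q_0$ has index $q_k$, and its kernel lies in $1\otimes M^k$,
where the added term is positive definite. So for small $\epsilon$ the
form $\tilde B_0$ is nondegenerate of index $q_k$.

Suppose that $B_t$ is degenerate for some $t\leq1$, and let $t_0>0$ be the
smallest such value. Then $B_t$ has index $q_k$ for $t<t_0$. Let $h\neq0$
lie in the kernel of $B_{t_0}$. At $t=t_0$ we have
\[ |Q_t(h,S_tg)|\leq\epsilon t^n|h|\,|S_tg|\leq\epsilon t^{n/2}|h|\,|g|,
\qquad g\in H^k. \]
By Lemma~\ref{lem-key},
\[ \dot B_{t_0}(h)\geq(n\epsilon-C\epsilon^2)\,t_0^{n-1}|h|^2, \]
which is positive if $\epsilon<n/C$. Let $K$ be a subspace of dimension
$q_k$ on which $B_{t_0}$ is negative definite. For $t$ slightly less than
$t_0$, the value $B_t(h)$ is negative of exact order $t_0-t$, and the
pairings of $h$ with $K$ are $O(t_0-t)$. So $B_t$ is negative definite on
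$K\oplus\RR h$, which contradicts the value of its index.

Thus $B_t$ has index $q_k$ for all $t$. Letting $\epsilon\to0$, we see
that $(-1)^kQ_t$ has index at most $q_k$, and (S2) gives $\wHR_k$. \qed

\medskip

This proves (b). To finish the proof of \eqref{eq-null}, let
$h=\sum e_i\otimes m_i$ be a nonzero element of $R^k(H_P)$.
Lemma~\ref{lem-est}(b), applied to $\tilde Q_t$, gives
$N_t(p)^2\leq C(-1)^kQ_t(p,p)$ for $p\in\Pi^k_t$. With
Lemma~\ref{lem-key}, this verifies the hypothesis of
Lemma~\ref{lem-persist} for $\lambda=l$. So $h$ is a null vector of $Q_t$
for all $0<t\leq1$.

Let $D$ be the largest degree of an $e_i$ with $m_i\neq0$. The vector
$t^{D-n/2}S_t^{-1}h$ is null for $\tilde Q_t$, and as $t\to0$ it tends to
$\sum_{\deg e_i=D}e_i\otimes m_i$. The limit is a nonzero null vector of
$\tilde Q_0$. By Lemma~\ref{lem-prod}, $D=0$ and $h=1\otimes m$ with
$m\in R^k(M_0)$. The origin was an arbitrary interior point of $P$, so
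$m\in R^k(M_y)$ for all interior $y$, and by continuity for all $y\in P$.
This completes the induction.

\subsection{From boxes to points}

\begin{lemma}\label{lem-interval}
For $n=1$, condition (c) implies (a).
\end{lemma}

{\bf Proof.} Let $j\leq k$, and assume by induction that all $M_y$ satisfy
$\HR_{j-1}$. We show that they satisfy $\wHR_j$, and that they satisfy
$\HR_j$ if $j<k$.

Move the origin to $y$ and shrink an interval to it, as in
Section~\ref{sec-shrink}. For $t>0$ the form $(-1)^j\tilde Q_t$ has index
$q_j$ on $H^j$, so for $t=0$ it has index at most $q_j$. By
Lemma~\ref{lem-prod}, $\tilde Q_0$ satisfies $\HR_{j-1}$, and then by (S2)
it satisfies $\wHR_j$. If $m\in\Pi^j(M_y)$, then $1\otimes m$ is primitive
for $\tilde Q_0$, and its square is a positive multiple of $w_y(m,m)$. So
$M_y$ satisfies $\wHR_j$.

Now let $j<k$. Identify $V^*$ with $\RR$ using a unit vector $u$, and take
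$P=[y-\eta,y]$ with $\eta$ small. A section of $\cL(\Sigma)$ is a pair
$g=(g_+,g_-)$ of polynomials in $u$ with the same constant term. For
$x=(u,0)$ we have $\la e^lx,g\ra=e^{yu}g_+$, hence
\[ Q(x\otimes m,g\otimes m')=w_y(m,g_+m'). \]
Let $m\in\Pi^j(M_y)$ and $h=x\otimes m\in H_P^{j+1}$. Apply
Lemma~\ref{lem-est}(a) to $H_P$ in degree $j+1$, and
Lemma~\ref{lem-est}(b) to $M_y$ in degree $j$:
\[ (-1)^{j+1}w_y(um,m)=(-1)^{j+1}Q(h,h)\geq-C\|Q(h,\cdot)\|_j^2
\geq-C\,(-1)^jw_y(m,m). \]
The constant is locally uniform in $y$. The interval $[y,y+\eta]$ gives
the same inequality with $-u$ in place of $u$. So Lemma~\ref{lem-persist}
applies to the family $M_y$ in both directions, and $R^j(M_y)$ is locally
constant. By the inclusion proved at the start of this section,
$1\otimes R^j(M_y)\subset R^j(H_P)$. The latter space is zero because
$j<k$. Hence $M_y$ satisfies $\HR_j$. \qed

\medskip

For general $n$, let $u_1,\ldots,u_n$ be the orthonormal basis. Call
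$F\subset U$ an $i$-box if it is a product of intervals in the first $i$
coordinates and points in the others. Let $(H_F,L_F,Q_F)$ be its triple,
for the weight restricted to the affine span of $F$. We show by
descending induction on $i$ that all $i$-boxes satisfy $\wHR_k$. The case
$i=n$ is (c), and the case $i=0$ is (a).

Let $F$ be an $i$-box with $i<n$, and put $u=u_{i+1}$ and $\nu=1+\kappa i$.
The translates $F+su$ all have the same space $H_F$, on which $u$ acts
through $M$. We have
\[ \partial_sQ_{F+su}(f,g)=Q_{F+su}(uf,g),\qquad L_{F+su}=L_F+\kappa su, \]
and the constants of these triples are $\nu-\kappa d$. So $H_F$, with the
forms $Q_{F+su}$ and with $z$ acting as $L_F/\nu$, is a weight on a small
interval. Its parameter is $\kappa/\nu>-1$. The distributions $\mu$ of a
box are tensor products of those of its factors. Hence the triple of
this weight on an interval $J$ is the triple of the $(i+1)$-box $F+Ju$,
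with $L$ divided by $\nu$. By Lemma~\ref{lem-interval}, $H_F$ satisfies
$\wHR_k$. This finishes the proof of Theorem~\ref{thm-main}. \qed

\subsection{Proof of Theorem~\ref{thm-HL}}

The pairing on $IH_\xi(\Sigma)$ is nondegenerate. It vanishes on
$F_k\times F_{n-k-1}$ for degree reasons, and by counting dimensions
$F_k^\perp=F_{n-k-1}$. The theorem therefore says that the form
$\la Tf,g\ra_\xi$ satisfies $\HR_k$ for all $k$. For $T=e^l$ this follows
from Theorem~\ref{thm-main} and the first example in
Section~\ref{sec-ex}.

For general $T$ we use induction on $n$, the case $n=0$ being clear, and
on the number of factors. Write $T=T'(b\pm\lambda)^{\pm1}$. Subtracting
some $\lambda_\sigma$ from $\lambda$, adjusting $b$ and rescaling, we may
assume that $\lambda\geq0$ and $b=1$. Since
$\prod_\sigma(\lambda-\lambda_\sigma)=0$, the eigenvalues of $\lambda$ on
$IH_\xi(\Sigma)$ are among the numbers $\lambda_\sigma(\xi)$. So
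$1\pm s\lambda$ is invertible for $0\leq s\leq1$. Put
\[ Q_s(f,g)=\la T'(1\pm s\lambda)^{\pm1}f,g\ra_\xi. \]
The form $Q_0$ satisfies the relations by induction. By (S1) and
continuity, it suffices to show that $Q_s$ is nondegenerate on each $F_k$.

Let $h\in F_k$ and $Q_s(h,F_k)=0$. Apply \eqref{eq-global} to $\lambda$.
The element $r_ih$ lies in $F_{k-a_i}$ of the fiber of
$\cL^{\tau_i}(\Sigma)$ at $\xi$, and it is orthogonal to $F_{k-a_i-1}$
there. This fiber is a fiber of $\cL(\Sigma/\tau_i)$. Each convex function
acts on it as a constant plus a convex function on $\Sigma/\tau_i$, and the
positivity conditions on the factors are inherited. So induction on the
dimension applies to each term, and gives
\[ (-1)^kQ_s(\lambda h,h)\geq0. \]
In the case of the plus sign, $g=(1+s\lambda)h\in F_{k+1}$ is primitive for
$Q_0$, and
\[ (-1)^{k+1}Q_0(g,g)=-s\,(-1)^kQ_s(\lambda h,h)\leq0. \]
So $g=0$ and $h=0$. In the case of the minus sign,
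$Q_0(h,\cdot)=Q_s(h,(1-s\lambda)\,\cdot)$ vanishes on $F_{k-1}$. Thus $h$
is primitive for $Q_0$, and
\[ (-1)^kQ_0(h,h)=-s\,(-1)^kQ_s(\lambda h,h)\leq0. \]
Again $h=0$. \qed

\begin{thebibliography}{BBFK}

\bibitem[AHL]{AHL} O.~Amini, J.~Huh, M.~Larson, {\em A decomposition
theorem for Lefschetz modules}, arXiv:2511.02026.

\bibitem[AAR]{AAR} G.~Andrews, R.~Askey, R.~Roy, {\em Special functions},
Cambridge Univ. Press, 1999.

\bibitem[BBFK]{BBFK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, L.~Kaup,
{\em Combinatorial intersection cohomology for fans}, Tohoku Math. J.
{\bf 54} (2002), 1--41.

\bibitem[Bo]{Bo} C.~Borell, {\em Convex set functions in $d$-space},
Period. Math. Hungar. {\bf 6} (1975), 111--136.

\bibitem[BrL]{BrL} H.~J.~Brascamp, E.~H.~Lieb, {\em On extensions of the
Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities
for log concave functions, and with an application to the diffusion
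equation}, J. Funct. Anal. {\bf 22} (1976), 366--389.

\bibitem[BL1]{BL1} P.~Bressler, V.~Lunts, {\em Intersection cohomology on
nonrational polytopes}, Compositio Math. {\bf 135} (2003), 245--278.

\bibitem[BL2]{BL2} P.~Bressler, V.~Lunts, {\em Hard Lefschetz theorem and
Hodge-Riemann relations for intersection cohomology of nonrational
polytopes}, Indiana Univ. Math. J. {\bf 54} (2005), 263--307.

\bibitem[B]{B} M.~Brion, {\em The structure of the polytope algebra},
Tohoku Math. J. {\bf 49} (1997), 1--32.

\bibitem[CL]{CL} J.~Carrell, D.~Lieberman, {\em Vector fields and Chern
numbers}, Math. Ann. {\bf 225} (1977), 263--273.

\bibitem[C]{C} E.~Cattani, {\em Mixed Lefschetz theorems and Hodge-Riemann
bilinear relations}, Int. Math. Res. Not. (2008), Art. ID rnn025.

\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, {\em Degeneration of
Hodge structures}, Ann. of Math. {\bf 123} (1986), 457--535.

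\bibitem[EW]{EW} B.~Elias, G.~Williamson, {\em The Hodge theory of Soergel
bimodules}, Ann. of Math. {\bf 180} (2014), 1089--1136.

\bibitem[FK]{FK} J.~Faraut, A.~Kor\'anyi, {\em Analysis on symmetric
cones}, Oxford Univ. Press, 1994.

\bibitem[HKM]{HKM} J.~Hofscheier, A.~Khovanskii, L.~Monin, {\em Cohomology
rings of toric bundles and the ring of conditions}, arXiv:2006.12043.

\bibitem[H]{H} L.~H\"ormander, {\em The analysis of linear partial
differential operators I}, Springer, 1983.

\bibitem[Ka]{Ka} S.~Karlin, {\em Total positivity}, Stanford Univ. Press,
1968.

\bibitem[K1]{K1} K.~Karu, {\em Hard Lefschetz theorem for nonrational
polytopes}, Invent. Math. {\bf 157} (2004), 419--447.

\bibitem[K2]{K2} K.~Karu, {\em Relative hard Lefschetz theorem for fans},
Adv. Math. {\bf 347} (2019), 859--903.

\bibitem[LP]{LP} M.~Larson, E.~Partida, {\em Hodge theory for combinatorial
projective bundles}, arXiv:2604.21925.

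\bibitem[MMS]{MMS} P.~Macias Marques, C.~McDaniel, A.~Seceleanu, {\em Higher
Lorentzian polynomials, higher Hessians, and the Hodge-Riemann relations
for graded oriented Artinian Gorenstein algebras in codimension two},
arXiv preprint, 2022.

\bibitem[M]{M} P.~McMullen, {\em On simple polytopes}, Invent. Math.
{\bf 113} (1993), 419--444.

\bibitem[P]{P} A.~Pr\'ekopa, {\em On logarithmic concave measures and
functions}, Acta Sci. Math. (Szeged) {\bf 34} (1973), 335--343.

\bibitem[R]{R} H.~Raufi, {\em Log concavity for matrix-valued functions and
a matrix-valued Pr\'ekopa theorem}, arXiv:1311.7343.

\bibitem[T]{T} V.~Timorin, {\em An analogue of the Hodge-Riemann relations
for simple convex polytopes}, Russian Math. Surveys {\bf 54} (1999),
381--426.

\end{thebibliography}

\end{document}
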